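\documentclass{amsart}
\usepackage{amssymb,enumerate,mathrsfs,fullpage}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Norm}[1]{\left\Vert #1 \right\Vert}
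\newcommand{\tw}[1]{\langle #1 \rangle}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Lattices that generate Gaussian Gabor frames in $L^2(\R^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a lattice $\Lambda \subseteq \R^{2d} = \C^d$ with $d \geq 2$, we ask when the time-frequency shifts of the Gaussian along $\Lambda$ form a frame for $L^2(\R^d)$. Suppose that the torus $\C^d/\Lambda$ has no nontrivial Hodge classes. This holds when its periods are algebraically independent, and so for almost every lattice. We prove that the shifts then form a frame if and only if $\Lambda$ has covolume less than $1$. The same is true for every nonzero finite combination of Hermite functions. For $d=2$ we classify all lattices that generate a Gaussian frame, by a finite arithmetic test. Both results come from a substitute for range functions that applies to noncommuting shifts: after an arbitrarily small change of weight, an invariant space of entire functions is governed by a coherent sheaf on $\C^d/\Lambda$.
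\end{abstract}

\maketitle

%INTRODUCTION==========================================================
\section{Introduction}\label{sec:intro}

This paper determines when the time-frequency shifts of a Gaussian along a lattice form a frame, for all lattices in dimension two and for an explicit class of full measure in each higher dimension. Identify $(x,\xi) \in \R^{2d}$ with $x - i\xi \in \C^d$, and write
\[ (\pi(x,\xi) f)(t) = e^{2\pi i \xi\cdot t} f(t-x), \qquad \varphi(t) = e^{-\pi |t|^2}. \]
Let $\Lambda \subseteq \C^d$ be a lattice of covolume $|\Lambda|$. The \emph{Gabor system} $\G(g,\Lambda) = (\pi(\lambda) g)_{\lambda \in \Lambda}$ is a \emph{frame} if $\sum_\lambda |\langle f, \pi(\lambda) g\rangle|^2$ is comparable to $\Norm{f}^2$ on $L^2(\R^d)$. We call $\Lambda$ \emph{generic} if the complex torus $X = \C^d/\Lambda$ has no nonzero rational cohomology class of type $(k,k)$ with $0<k<d$. Every lattice with algebraically independent periods is generic. Our first main result, Theorem \ref{thm:generic}, says that for $d \geq 2$, every generic $\Lambda$, and every nonzero polynomial $p$,
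\[ \G(p\varphi,\Lambda) \text{ is a frame} \iff |\Lambda| < 1. \]
Our second, Theorem \ref{thm:plane}, treats all lattices in $\C^2$. It says that $\G(\varphi,\Lambda)$ is a frame if and only if $|\Lambda|<1$ and there is no pair consisting of an integer $r \geq 1$ and a Hermitian form $D \neq 0$ with
\[ \im D(\Lambda,\Lambda) \subseteq \Z, \qquad 0 \leq D \leq rI, \qquad |\Lambda| \det D = r(r-1). \]
Other Gaussians reduce to $\varphi$ by a linear symplectic change of the lattice.

For $d=1$, Lyubarskii \cite{L} and Seip and Wallst\'en \cite{S,SW} proved in 1992 that $\G(\varphi,\Lambda)$ is a frame exactly when $|\Lambda|<1$. For $d \geq 2$ this condition is still necessary, but product lattices show that it is not sufficient. Special families of lattices were analyzed by Gr\"ochenig \cite{G2}; Pfander and Rashkov \cite{PR}; Gr\"ochenig and Lyubarskii \cite{GL}; and Romero, Ulanovskii, and Zlotnikov \cite{RUZ}. The strongest general result known to us is due to Luef and Wang \cite{LW}. They obtain a Gaussian frame when the torus has no proper subvarieties of positive dimension and $|\Lambda| < d!/d^d$. This bound decays exponentially with $d$, and it leaves open whether the one-dimensional theorem holds for almost every lattice. Theorem \ref{thm:generic} shows that it does. Recent advances on other windows concern the line \cite{DGLST,FP}, or allow the window to depend on the lattice \cite{CP}.

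For $d=2$, our results reach the constant $1$ under the hypothesis of Luef and Wang. For $d\geq 3$, our hypothesis is stronger than theirs, and we do not classify the remaining null set of lattices.

When the operators $\pi(\lambda)$ commute, the Zak transform describes each invariant subspace by a range function, and frame inequalities become pointwise conditions. Iverson \cite{I} develops this method for abelian subgroups of locally compact groups, and applies it to Gabor systems with critical sampling. For a typical lattice the shifts generate a von Neumann algebra of type II, and no such pointwise description exists. The new idea here is that a finite-rank description returns if the Gaussian weight is allowed to increase slightly. The failure of the frame inequality produces an invariant Hilbert space of entire functions. We resolve this space by its successive spaces of relations, raising the weight a little each time, and we show that the resulting complex has finite-dimensional homology at every point. Its homology sheaves are therefore coherent, and their Chern classes bring the arithmetic of $\Lambda$ into the problem.

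Section \ref{sec:modules} sets up invariant subspaces of vector-valued Fock spaces and their dimensions. The resolution is constructed in Section \ref{sec:resolution}. In Section \ref{sec:sheaves} we turn it into a coherent sheaf with a vanishing property. Section \ref{sec:generic} applies this to generic lattices, and ends with a sampling theorem for the shift-invariant space of the multivariate Gaussian. Section \ref{sec:plane} contains the classification in dimension two.

%MODULES===============================================================
\section{Invariant subspaces of Fock spaces}\label{sec:modules}

Fix a lattice $\Lambda \subseteq \C^d$ and a half-open fundamental parallelepiped $\Omega \ni 0$. Write $z \cdot w = \sum z_j w_j$. For $a \in \R$ and $\zeta \in \C^d$, put
\[ e_{a,\zeta}(z) = \exp\bigl( \pi a ( z \cdot \overline{\zeta} - |\zeta|^2/2 ) \bigr), \qquad \text{so that} \quad |e_{a,\zeta}(z)|^2 e^{-\pi a |z|^2} = e^{-\pi a |z-\zeta|^2}. \]

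\begin{defn}
A \emph{module of weight $a$} is a separable Hilbert space $\Hs$ with unitaries $(\rho(\lambda))_{\lambda \in \Lambda}$ satisfying
\[ \rho(\lambda)\rho(\mu) = e^{-\pi i a \im(\lambda \cdot \overline{\mu})} \rho(\lambda+\mu). \]
A \emph{morphism} is a bounded intertwining operator between modules of the same weight. A module is \emph{free} if it comes with an orthogonal projection $\one_\Omega$ whose conjugates $\one_{\Omega+\lambda} = \rho(\lambda) \one_\Omega \rho(\lambda)^{-1}$ are pairwise orthogonal and sum to the identity. If $M$ is a closed invariant subspace of a free module, with projection $P_M$, its \emph{von Neumann dimension} is
\[ \dim_\Lambda M = \Norm{\one_\Omega P_M}_{\HS}^2. \]
\end{defn}

On a free module, the \emph{Zak transform} $s \mapsto (\one_\Omega \rho(\lambda)^{-1} s)_{\lambda \in \Lambda}$ is a unitary onto $\ell^2(\Lambda; \ran \one_\Omega)$ that carries $\rho$ to a twisted shift. In particular, $\ell^2(\Lambda;\C^m)$ with that shift is a free module of dimension $m$. The next lemma is standard.

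\begin{lemma}\label{lem:dim}
A morphism $A$ of free modules satisfies $\Norm{\one_\Omega A}_{\HS} = \Norm{A \one_\Omega}_{\HS}$ and $\dim_\Lambda (\ker A)^\perp = \dim_\Lambda \overline{\ran A}$.
\end{lemma}

\begin{proof}
We have
\[ \Norm{\one_\Omega A}_{\HS}^2 = \sum_\lambda \Norm{\one_\Omega A \one_{\Omega+\lambda}}_{\HS}^2 = \sum_\lambda \Norm{\one_{\Omega-\lambda} A \one_\Omega}_{\HS}^2 = \Norm{A \one_\Omega}_{\HS}^2. \]
For the second claim, apply this to the partial isometry in the polar decomposition of $A$.
\end{proof}

Let $\Hs$ have weight $a$, and let $\eps>0$. We write $L^2_\eps(\Hs) = L^2(\C^d, e^{-\pi\eps|z|^2}dz; \Hs)$. With multiplication by the indicator of $\Omega$ and the action
\begin{equation}\label{eq:action}
(\rho(\lambda) s)(z) = e_{\eps,\lambda}(z)\, \rho_{\Hs}(\lambda) s(z-\lambda),
\end{equation}
this is a free module of weight $a + \eps$. The entire functions in it form the \emph{Fock space} $\F_\eps(\Hs)$, which is closed and invariant. We regard $\C$ as a module of weight $0$, and abbreviate $\F_\eps = \F_\eps(\C)$. The reproducing kernel of $\F_\eps$ is $\eps^d e^{\pi \eps z \cdot \overline{w}}$. Hence the maps
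\begin{equation}\label{eq:J}
J_z \colon \Hs \to \F_\eps(\Hs), \qquad J_z u = \eps^{d/2} e_{\eps,z}(\cdot)\, u,
\end{equation}
are isometries, with $J_z^* s = \eps^{-d/2} e^{-\pi\eps|z|^2/2} s(z)$. If $M \subseteq \F_\eps(\Hs)$ is closed and invariant, with orthonormal basis $(s_i)$, then
\begin{equation}\label{eq:dimformula}
\dim_\Lambda M = \int_\Omega \sum_i \Norm{s_i(z)}^2 e^{-\pi\eps|z|^2}\, dz = \eps^d \int_\Omega \Norm{P_M J_z}_{\HS}^2\, dz.
\end{equation}
Thus $\dim_\Lambda \F_\eps = \eps^d |\Lambda|$. The integrands are $\Lambda$-periodic and each $\Norm{s_i}^2$ is subharmonic. So if $\dim_\Lambda M < \infty$, then $P_M J_z$ is Hilbert--Schmidt for \emph{every} $z$.

Write $(W_\zeta F)(z) = e_{1,\zeta}(z) F(z-\zeta)$. The Bargmann transform is a unitary $L^2(\R^d) \to \F_1$ that takes $\pi(\zeta)$ to a unimodular multiple of $W_\zeta$, and the functions $p\varphi$ onto the polynomials \cite[\S 3.4]{G1}. If $g = \pi(x)(p\varphi)$ with $x \in \C^d$, it turns $\langle \cdot, g\rangle$ into a \emph{jet functional}
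\[ \ell(F) = \sum_{|\gamma| \leq \deg p} b_\gamma\, \partial^\gamma F(x). \]
For $g = \varphi$, this is a multiple of $F(0)$. Schwartz windows always satisfy the upper frame bound. We express the failure of the lower bound by a variant of Beurling's method of weak limits.

\begin{lemma}\label{lem:limit}
Let $\ell_1,\dotsc,\ell_N$ be jet functionals, and suppose that $\sum_{j,\lambda} |\ell_j(W_\lambda F)|^2$ is not bounded below on the unit sphere of $\F_1$. Then there is a nonzero Hilbert space $\Ns$ of entire functions, with locally bounded point evaluations, such that $(W_\lambda)_{\lambda \in \Lambda}$ makes $\Ns$ a module of weight $1$ and every $\ell_j$ vanishes on $\Ns$.
\end{lemma}

\begin{proof}
Choose unit vectors $F_n$ for which the sums tend to $0$, and set
\[ K_n(z,w) = \sum_{\lambda \in \Lambda} (W_\lambda F_n)(z) \overline{(W_\lambda F_n)(w)}. \]
The function $K_n(z,z) e^{-\pi|z|^2}$ is periodic with integral $1$ over $\Omega$. By the mean value inequality it is bounded independently of $n$. By Montel's theorem, a subsequence of $(K_n)$ converges locally uniformly to a nonzero positive definite kernel $K$, holomorphic in $(z,\overline{w})$. Let $\Ns$ be its reproducing kernel Hilbert space. The identity
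\[ K(z,w) = e_{1,\lambda}(z) \overline{e_{1,\lambda}(w)} K(z-\lambda,w-\lambda) \]
passes to the limit, and it makes $W_\lambda$ unitary on $\Ns$. The squared norm of $\ell_j$ on $\Ns$ is found by applying $\ell_j$ to $K$ in $z$ and its conjugate in $w$. It therefore equals $\lim_n \sum_\lambda |\ell_j(W_\lambda F_n)|^2 = 0$.
\end{proof}

%RESOLUTION============================================================
\section{A resolution with finite-dimensional homology}\label{sec:resolution}

Fix a module $\Hs_0$, a number $\eps_1>0$, and a closed invariant subspace $\Hs_1 \subseteq \F_{\eps_1}(\Hs_0)$ whose orthogonal complement has finite von Neumann dimension. Put $\eps_{k+1} = 16 d\, \eps_k$. For $k \geq 1$, define recursively
\begin{gather*}
T_k(z) \colon \Hs_k \to \Hs_{k-1}, \qquad T_k(z) s = \eps_k^{-d/2} s(z), \\
\Hs_{k+1} = \{ s \in \F_{\eps_{k+1}}(\Hs_k) : T_k(z) s(z) = 0 \text{ for all } z \in \C^d \}.
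\end{gather*}
Also set $T_0 = 0$. The operators $T_k(z)$ depend holomorphically on $z$, and by \eqref{eq:action},
\begin{equation}\label{eq:cov}
T_k(z) \rho(\lambda) = e_{\eps_k,\lambda}(z)\, \rho(\lambda) T_k(z-\lambda).
\end{equation}
So $\Hs_{k+1}$ is again a module, and $T_k(z) T_{k+1}(z) = 0$. The recursion imitates the construction of syzygies from kernel bundles in algebraic geometry. Here all the terms may be infinite-dimensional, and nothing is assumed about the regularity of the projection onto $\Hs_1$. The next theorem is the analytic core of the paper.

\begin{theorem}\label{thm:resolution}
For every $z \in \C^d$ and $k \geq 1$, the range of $T_k(z)$ is a closed subspace of finite codimension in $\ker T_{k-1}(z)$.
\end{theorem}

\begin{proof}
Let $P_k$ be the projection of $\F_{\eps_k}(\Hs_{k-1})$ onto $\Hs_k$, and let $J_z^k \colon \Hs_{k-1} \to \F_{\eps_k}(\Hs_{k-1})$ be as in \eqref{eq:J}. By induction, we will find projections $Q_k$ onto invariant subspaces of $\F_{\eps_k}(\Hs_{k-1})$ with finite von Neumann dimension, such that
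\begin{equation}\label{eq:induct}
\Norm{P_k J_z^k u}^2 + \Norm{Q_k J_z^k u}^2 \geq \tfrac12 \Norm{u}^2 \qquad \text{for all } z \in \C^d \text{ and } u \in \ker T_{k-1}(z).
\end{equation}
This is enough. Indeed, $Q_k J_z^k$ is compact, so the restriction of $P_k J_z^k$ to $\ker T_{k-1}(z)$ has closed range and finite-dimensional kernel. Up to a positive scalar, that restriction is the adjoint of $T_k(z) \colon \Hs_k \to \ker T_{k-1}(z)$.

For $k=1$, take $Q_1 = I - P_1$. Now suppose that $Q_k$ has been found. Write
\[ \eps = \eps_k, \qquad \eps' = \eps_{k+1}, \qquad \theta = \Bigl( \frac{\eps'}{\eps+\eps'} \Bigr)^d, \]
so that $\eps/\eps' \leq 1/16$ and $1 - \theta \leq 1/16$. By \eqref{eq:cov}, the operator
\[ M \colon \F_{\eps'}(\Hs_k) \to \F_{\eps+\eps'}(\Hs_{k-1}), \qquad (Ms)(y) = T_k(y) s(y), \]
is a morphism. Its kernel is $\Hs_{k+1}$. Let $Q_{k+1}$ be the spectral projection of $M^*M$ for the open interval $(0,1/8)$.

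\smallskip
\noindent\emph{Step 1: the inequality \eqref{eq:induct} holds for $k+1$.}
A vector $u \in \ker T_k(z)$ is a function in $\F_\eps(\Hs_{k-1})$ with $u(z) = 0$. We have
\[ \Norm{M J_z^{k+1} u}^2 = (\eps'/\eps)^d \int_{\C^d} e^{-\pi\eps'|y-z|^2} \Norm{u(y)}^2 e^{-\pi\eps|y|^2}\, dy. \]
Replacing $u$ with $e_{\eps,-z}\, u(\cdot + z)$, we may evaluate the right side with $z=0$. Expand $u = \sum_{m \geq 1} u_m$ in homogeneous polynomials. Orthogonality and scaling give
\[ \Norm{M J_z^{k+1} u}^2 = \theta \sum_{m \geq 1} \Bigl( \frac{\eps}{\eps+\eps'} \Bigr)^m \Norm{u_m}^2 \leq \tfrac{1}{16} \Norm{u}^2. \]
Since $I - P_{k+1} - Q_{k+1} \leq 8 M^*M$, the inequality follows.

\smallskip
\noindent\emph{Step 2: the range of $Q_{k+1}$ has finite von Neumann dimension.}
Let $R$ be the spectral subspace of $MM^*$ for $(0,1/8)$. Since $M$ maps $\ran Q_{k+1}$ injectively into $R$, it suffices by Lemma \ref{lem:dim} to show that $\dim_\Lambda R < \infty$.

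Define
\[ V \colon \F_{\eps+\eps'}(\Hs_{k-1}) \to L^2_{\eps'}\bigl( \F_\eps(\Hs_{k-1}) \bigr), \qquad (Vs)(y) = e^{-\pi\eps|y|^2/2} J_y^k s(y). \]
This is an isometric morphism. On entire functions $t$, its adjoint is $(V^*t)(y) = \eps^{-d/2} t(y)(y)$. Let $\Pi$ be the projection of the target space onto its entire functions. The projections $P_k$ and $Q_k$ act on this space pointwise in $y$, and they commute with $\Pi$. Thus $M^* = \Pi P_k V$. The reproducing formula gives
\begin{align*}
(\Pi V s)(y)(x) &= \eps^{d/2} (\eps')^d \int_{\C^d} e^{\pi(\eps' y + \eps x)\cdot \overline{w}} s(w) e^{-\pi(\eps+\eps')|w|^2}\, dw \\
&= \eps^{d/2} \theta\, s\Bigl( \frac{\eps' y + \eps x}{\eps+\eps'} \Bigr).
\end{align*}
Hence $V^* \Pi V = \theta I$, and $\Norm{(I-\Pi)Vs}^2 = (1-\theta)\Norm{s}^2$. For $s \in R$, it follows that
\[ \Norm{P_k V s}^2 = \Norm{M^* s}^2 + \Norm{P_k (I-\Pi) V s}^2 \leq \bigl( \tfrac18 + \tfrac1{16} \bigr) \Norm{s}^2 \leq \tfrac14 \Norm{s}^2. \]
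On the other hand, $R \subseteq \overline{\ran M}$, so $s(y) \in \ker T_{k-1}(y)$ for all $y$. Apply \eqref{eq:induct} to $u = s(y)$ and integrate. Together with the last estimate, this yields
\[ \Norm{Q_k V s}^2 \geq \tfrac14 \Norm{s}^2 \qquad \text{for } s \in R. \]
Evaluation at $y$ has norm $(\eps+\eps')^{d/2} e^{\pi(\eps+\eps')|y|^2/2}$ on $\F_{\eps+\eps'}(\Hs_{k-1})$. So Lemma \ref{lem:dim}, applied to $A = Q_k V P_R$, gives
\[ \tfrac14 \dim_\Lambda R \leq \Norm{A \one_\Omega}_{\HS}^2 = \Norm{\one_\Omega A}_{\HS}^2 \leq (\eps+\eps')^d \int_\Omega \Norm{Q_k J_y^k}_{\HS}^2\, dy. \]
The right side is finite by \eqref{eq:dimformula}.
\end{proof}

%SHEAVES===============================================================
\section{Coherent range functions}\label{sec:sheaves}

Let $q \colon \C^d \to X = \C^d/\Lambda$ be the quotient map. We identify a Hermitian form $D(z,w) = \sum D_{jk} z_j \overline{w_k}$ with the class of $\frac{i}{2} \sum D_{jk}\, dz_j \wedge d\overline{z_k}$ in $H^{1,1}(X,\R)$. The integral classes are those with $\im D(\Lambda,\Lambda) \subseteq \Z$, and they form the group $\NS(X)$. The identity matrix corresponds to a K\"ahler class $\omega$. Inequalities between classes are meant as inequalities between Hermitian forms. A closed positive $(1,1)$-current has class $\geq 0$, as one sees by averaging its translates.

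\subsection{Twisted cohomology}
The following is a twisted form of the $L^2$ cohomology of coherent sheaves, due to Campana and Demailly \cite{CD} and Eyssidieux \cite{E}. We include what we need.

\begin{defn}
Let $\Hs$ be a module of weight $a$, and let $b \in \R$. We define two sheaves on $X$, whose sections over $U$ are holomorphic functions $s \colon q^{-1}(U) \to \Hs$.
\begin{enumerate}[(i)]
\item For $\Os_\Hs$, we require $s(z) = e_{-a,\lambda}(z) \rho(\lambda) s(z-\lambda)$ for all $\lambda \in \Lambda$.
\item For $\Ss_b(\Hs)$, we require $\int_{q^{-1}(K)} \Norm{s(z)}^2 e^{-\pi(b-a)|z|^2} dz < \infty$ for all compact $K \subseteq U$.
\end{enumerate}
Put $\Ls_b = \Ss_b(\C)$. For a coherent sheaf $\A$ on $X$, put $H^i(\A\tw{b}) = H^i(X, \A \otimes_{\Os_X} \Ls_b)$.
\end{defn}

The sheaf $\Os_\Hs$ consists of the sections of a holomorphic Hilbert bundle with fiber $\Hs$ and metric $\Norm{s(z)}^2 e^{\pi a|z|^2}$. Now let $U$ be a small ball with a fixed lift $\tilde{U}$, and use the action \eqref{eq:action} with $\eps = b-a$. The Zak transform $s \mapsto ( (\rho(\lambda)^{-1} s)|_{\tilde{U}} )_\lambda$ identifies $\Ss_b(\Hs)|_U$ with the sheaf of holomorphic $\ell^2(\Lambda;\Hs)$-valued functions.

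\begin{lemma}\label{lem:cohom}
Let $b>0$, and let $E$ be a Hermitian holomorphic vector bundle on $X$.
\begin{enumerate}[(i)]
\item $\Ls_b$ is a flat $\Os_X$-module. So short exact sequences of coherent sheaves give long exact sequences of the groups $H^i(\,\cdot\,\tw{b})$.
\item $H^i(E\tw{b})$ is computed by the $q^*E$-valued $(0,i)$-forms $u$ on $\C^d$ for which $u$ and $\overline{\partial} u$ are square integrable against $e^{-\pi b|z|^2}$. It vanishes for $i>d$, and for all $i \geq 1$ if $E$ is unitary flat.
\item If $\Hs$ has weight $a<b$, then $H^i(X,\Ss_b(\Hs)) = 0$ for $i \geq 1$.
\item $\dim_\Lambda H^0(E\tw{b}) < \infty$. If $G \subseteq E$ is a coherent subsheaf with $E/G$ of finite length $m$, and $H^1(G\tw{b}) = 0$, then $m \leq \dim_\Lambda H^0(E\tw{b})$ and $H^1(E\tw{b}) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Os^k \to \Os^l \to \Os^m$ be exact near a point. By Cartan's Theorem B and the open mapping theorem, each element of the kernel on a small ball has a preimage whose $L^2$ norm on a smaller ball is controlled by the $L^2$ norm of that element. Applying this in each coordinate shows that the sequence stays exact for $\ell^2$-valued germs. This is flatness.

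(ii), (iii) Form the sheaves on $X$ of $(0,i)$-forms $u$ on $q^{-1}(U)$ such that $u$ and $\overline{\partial}u$ are square integrable for the relevant weight over preimages of compact sets. They are fine sheaves. They resolve $E \otimes \Ls_b$, respectively $\Ss_b(\Hs)$, by H\"ormander's $L^2$ estimate on balls applied in each coordinate of the Zak transform. A unitary flat bundle becomes trivial, with constant metric, on $\C^d$. So the vanishing statements follow from H\"ormander's estimate on $\C^d$ for the weights $\pi b|z|^2$ and $\pi(b-a)|z|^2$, again applied in coordinates; see \cite[Chapter VIII]{D}.

(iv) The $L^2$ sections of $q^*E$ form a free module of weight $b$, with $(\rho(\lambda)s)(z) = e_{b,\lambda}(z) s(z-\lambda)$. On the holomorphic ones, evaluation at points of $\Omega$ is uniformly bounded. This gives finite dimension, as in \eqref{eq:dimformula}. The sheaf $(E/G) \otimes \Ls_b$ has finite support, so it has no higher cohomology. Its global sections form $\ell^2(\Lambda;\C^m)$. The map from $H^0(E\tw{b})$ to this space records finitely many derivatives of each $\rho(\lambda)^{-1}s$, so it is a morphism. It is onto when $H^1(G\tw{b}) = 0$. Now use Lemma \ref{lem:dim} and the long exact sequence.
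\end{proof}

In the next proposition we use the theorem of Uhlenbeck and Yau \cite{UY} that a slope-stable bundle on a compact K\"ahler manifold has a Hermitian--Einstein metric. We also use the following consequence of Bando and Siu \cite[Corollary 3]{BS}: a stable reflexive sheaf with $c_1 = 0$ and $c_2 = 0$ in rational cohomology is a unitary flat bundle. Its application to generic tori is due to Voisin \cite{Vo} and Verbitsky \cite{Ve}.

\begin{prop}\label{prop:vanish}
Let $\A$ be a coherent sheaf on $X$, and let $b>0$.
\begin{enumerate}[(i)]
\item If $d=2$, then $H^i(\A\tw{b}) = 0$ for $i \geq 3$. Moreover, $H^2(\A\tw{b}) = 0$ if there is a K\"ahler class $h$ such that $(c_1(G) + b \rk(G)\, \omega)\cdot h > 0$ for every nonzero torsion-free quotient $G$ of $\A$.
\item If $d \geq 2$ and $\Lambda$ is generic, then $H^i(\A\tw{b}) = 0$ for $i \geq 2$.
\end{enumerate}
\end{prop}

\begin{proof}
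A sheaf map whose kernel and cokernel have finite support induces isomorphisms on $H^i(\,\cdot\,\tw{b})$ for $i \geq 2$. We use this freely.

(i) A torsion-free sheaf on a surface has finite colength in its double dual, which is locally free. A torsion sheaf is supported on a set of real dimension at most $2$. With Lemma \ref{lem:cohom}(ii), this proves the first claim.

For a curve $C \subseteq X$, the first claim shows that $H^2(\Os_C\tw{b})$ is a quotient of $H^2(\Os_X\tw{b}) = 0$. Compact curves are projective. So every coherent sheaf on a reduced irreducible curve $C$ is linked to some $\Os_C^m$ by maps with finitely supported kernels and cokernels. Filtering, we see that $H^2$ vanishes for all torsion sheaves.

By the Harder--Narasimhan and Jordan--H\"older filtrations, it remains to treat an $h$-stable bundle $E$ with $(c_1(E) + b\rk(E)\,\omega)\cdot h > 0$. Give $X$ the flat metric in the class $h$, give $E$ a Hermitian--Einstein metric, and multiply the latter by $e^{-\pi b|z|^2}$ on $\C^2$. The mean curvature is then a positive constant times the identity. It is also the curvature term in the Bochner--Kodaira--Nakano identity for $(2,2)$-forms. The canonical bundle is trivial, so the $L^2$ existence theorem on complete K\"ahler manifolds \cite[Chapter VIII, \S 4]{D} gives $H^2(E\tw{b}) = 0$.

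(ii) Every sheaf has $c_1 = 0$, so the case $d=2$ follows from (i). Let $d \geq 3$. Then every sheaf also has $c_2 = 0$. The torus has no proper subvariety of positive dimension, since its class would be a nonzero Hodge class. So $\A$ has a finite filtration whose quotients either have finite support or are stable and torsion-free. A quotient of the second kind has finite colength in its double dual, which is unitary flat. Apply Lemma \ref{lem:cohom}(ii).
\end{proof}

\subsection{Factorization through a coherent sheaf}
Let $\Hs$ have weight $1$, and let $E$ be a holomorphic vector bundle on $X$. A \emph{bundle map} $\psi \colon \Os_\Hs \to E$ is given by a holomorphic family of bounded operators $\psi(z) \colon \Hs \to E_{q(z)}$ with
\[ \psi(z)\rho(\lambda) = e_{1,\lambda}(z) \psi(z-\lambda). \]
For instance, evaluation on the space $\Ns$ of Lemma \ref{lem:limit} is a bundle map $\Os_\Ns \to \Os_X$. The sheaf $\B$ below is our replacement for a range function.

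\begin{theorem}\label{thm:factor}
Suppose that $d=2$, or that $d \geq 3$ and $\Lambda$ is generic. Let $\psi \colon \Os_\Hs \to E$ be a bundle map, and let $b_0 > 1$. Then $\psi$ factors through a coherent quotient $\B$ of $\Os_\Hs$ with the following properties.
\begin{enumerate}[(i)]
\item $H^1(\B\tw{b}) = 0$ for all $b \geq b_0$.
\item Every torsion-free quotient $G$ of $\B$ satisfies $c_1(G) + \rk(G)\, \omega \geq 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\eps_1$ so small that $1 + \eps_1 + \dots + \eps_{2d} < b_0$, where $\eps_{k+1} = 16d\,\eps_k$. Put $\Hs_0 = \Hs$. Let $\Hs_1$ be the kernel of the morphism $s \mapsto \psi s$ from $\F_{\eps_1}(\Hs)$ to $H^0(E\tw{1+\eps_1})$. Its orthogonal complement has finite von Neumann dimension, by Lemmas \ref{lem:dim} and \ref{lem:cohom}(iv). So Section \ref{sec:resolution} applies. By \eqref{eq:cov}, the operators $T_k$ define two complexes of sheaves, $\Os_{\Hs_\bullet}$ and $\Ss_b(\Hs_\bullet)$. Let $\A_k$ be the homology of the first in degree $k$, and put $\B = \A_0$. Since $\psi(z) T_1(z) = 0$, the map $\psi$ factors through $\B$.

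We claim that $\A_k$ is coherent and that $\Ss_b(\Hs_\bullet)$ has homology $\A_k \otimes \Ls_b$. Fix a point $z_0$. By Theorem \ref{thm:resolution},
\[ \Hs_k = \ran T_{k+1}(z_0) \oplus Y_k \oplus (\ker T_k(z_0))^\perp, \qquad \dim Y_k < \infty. \]
The block of $T_k(z)$ from $(\ker T_k(z_0))^\perp$ to $\ran T_k(z_0)$ is invertible for $z$ near $z_0$. Holomorphic Gaussian elimination splits off these blocks one at a time. So in any bounded range of degrees, the complex is isomorphic near $z_0$ to the direct sum of a split exact complex and a holomorphic complex on the spaces $Y_k$. This proves coherence. After the Zak transform, $T_k$ acts on $\Ss_b(\Hs_k)$ coordinatewise, so the same splitting applies to the second complex. The multiplication map $\Os_{\Hs_k} \otimes \Ls_b \to \Ss_b(\Hs_k)$ respects the splitting and is an isomorphism on the finite-rank summands. It therefore induces an isomorphism on homology. Flatness of $\Ls_b$ completes the proof of the claim.

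(i) Let $\mathcal{R}_k \subseteq \mathcal{Z}_k \subseteq \Ss_b(\Hs_k)$ be the sheaves of boundaries and cycles. For $k \leq 2d$, the sheaf $\Ss_b(\Hs_k)$ has no higher cohomology, by Lemma \ref{lem:cohom}(iii). Hence
\[ H^1(\B\tw{b}) \cong H^2(X,\mathcal{R}_0), \qquad H^{k+2}(X,\mathcal{R}_k) \cong H^{k+3}(X,\mathcal{Z}_{k+1}) \quad (0 \leq k < 2d). \]
Proposition \ref{prop:vanish} gives $H^{k+3}(\A_{k+1}\tw{b}) = 0$. So the last group is a quotient of $H^{k+3}(X,\mathcal{R}_{k+1})$. By induction, $H^1(\B\tw{b})$ is a quotient of $H^{2d+1}(X,\mathcal{R}_{2d-1})$. This group vanishes, because $X$ is a manifold of real dimension $2d$.

(ii) Let $r = \rk G$. By the splitting above, $\Os_\Hs \to G$ factors locally through a holomorphic projection onto a trivial bundle of finite rank. Outside an analytic set of codimension at least $2$, the sheaf $G$ is locally free, and $G^\vee$ is thus a subbundle of the dual Hilbert bundle. So a local generator of the line bundle $\det G^\vee$ gives a holomorphic function $\sigma \not\equiv 0$ with values in $\bigwedge^r \Hs^*$, which extends over that set by Hartogs' theorem. The expression $\Norm{\sigma(z)}^2 e^{-\pi r|z|^2}$ defines a singular metric on $\det G^\vee$. Consequently $c_1(G) + r\omega$ is represented by the positive current $\frac{i}{2\pi} \partial\overline{\partial} \log \Norm{\sigma}^2$.
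\end{proof}

%GENERIC===============================================================
\section{Gabor frames over generic lattices}\label{sec:generic}

We can now prove the sharp density theorem. With $N=1$ and $g_1 = \varphi$, it is the higher-dimensional form of the theorem of Lyubarskii, Seip, and Wallst\'en. The exceptional set of lattices does not depend on the windows.

\begin{theorem}\label{thm:generic}
Let $d \geq 2$, and let $\Lambda \subseteq \C^d$ be generic. Let $g_j = \pi(x_j)(p_j \varphi)$, $1 \leq j \leq N$, be linearly independent, where the $p_j$ are polynomials and $x_j \in \Omega$.
\begin{enumerate}[(i)]
\item The system $\bigcup_j \G(g_j,\Lambda)$ is a frame for $L^2(\R^d)$ if $|\Lambda| < N$. It is incomplete if $|\Lambda|>N$.
\item For every nonzero polynomial $p$, the system $\G(p\varphi,\Lambda)$ is a frame if and only if $|\Lambda|<1$. It is a Riesz sequence if and only if $|\Lambda|>1$.
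\end{enumerate}
\end{theorem}

The proof requires a lemma saying that an invariant space satisfies no differential equation.

\begin{lemma}\label{lem:jets}
Suppose that every $\Lambda$-periodic meromorphic function on $\C^d$ is constant. Let $\Ns \neq 0$ be a space of entire functions that is invariant under $(W_\lambda)_{\lambda \in \Lambda}$. Then for each $m$, and all $z$ outside a proper analytic set, every Taylor polynomial of degree $m$ at $z$ is attained by an element of $\Ns$.
\end{lemma}

\begin{proof}
Otherwise, the vectors $(\partial^\alpha F)_{|\alpha| \leq m}$, $F \in \Ns$, fail to have full rank over the field $\mathbb{K}$ of meromorphic functions. Then a nonzero differential operator $a(z,\partial)$ with coefficients in $\mathbb{K}$ annihilates $\Ns$. Let $k \geq 1$ be the least order of such an operator. By minimality, an annihilating operator of order $k$ is determined by its principal symbol. Along with $a(z,\partial)$, the operator
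\[ W_\lambda^{-1} a(z,\partial) W_\lambda = a(z+\lambda, \partial + \pi\overline{\lambda}) \]
annihilates $\Ns$. So the $\mathbb{K}$-space of these principal symbols is invariant under translation by $\Lambda$. Its reduced row echelon basis is unique, so that basis is periodic, hence constant.

We may therefore take $a = a_k(\partial) + a_{k-1}(z,\partial) + \dotsb$, where $a_j$ is homogeneous of degree $j$ in $\partial$ and $a_k \neq 0$ has constant coefficients. This operator equals each of its conjugates, whence
\[ a_{k-1}(z+\lambda,\xi) - a_{k-1}(z,\xi) = -\pi \overline{\lambda} \cdot \nabla a_k(\xi). \]
Fix $\xi$ with $\nabla a_k(\xi) \neq 0$. The first derivatives of $a_{k-1}(\cdot,\xi)$ are periodic, so that function is affine. The left side is then complex linear in $\lambda$, while the right side is antilinear and nonzero. This is impossible, since $\Lambda$ spans $\C^d$ over $\R$.
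\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:generic}.}
(i) Let $\ell_1,\dotsc,\ell_N$ be the jet functionals of the windows, and let $n$ bound their orders. If the system is complete, its coefficient map is an injective morphism $\F_1 \to \ell^2(\Lambda;\C^N)$, so $|\Lambda| \leq N$. This holds for every lattice.

Now suppose that the system is not a frame, and take $\Ns$ from Lemma \ref{lem:limit}. We will show that $|\Lambda| \geq N$. Fix $m \geq n$ and $b>1$. Let $R_m = \C[v_1,\dotsc,v_d]/(v)^{m+1}$, which has dimension $\nu_m = \binom{m+d}{d}$. Let $E_m$ be the bundle obtained from $\C^d \times R_m$ by identifying $(z-\lambda,c)$ with $(z, e^{\pi v \cdot \overline{\lambda}} c)$. It is an iterated extension of $\nu_m$ trivial line bundles, so Lemma \ref{lem:dim} gives
\begin{equation}\label{eq:upper}
\dim_\Lambda H^0(E_m\tw{b}) \leq \nu_m b^d |\Lambda|.
\end{equation}
Let $\psi(z)F$ be the Taylor polynomial of $v \mapsto F(z+v)$ in $R_m$. Since
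\[ (W_\lambda F)(z+v) = e_{1,\lambda}(z) e^{\pi v \cdot \overline{\lambda}} F(z-\lambda+v), \]
this defines a bundle map $\psi \colon \Os_\Ns \to E_m$.

Apply Theorem \ref{thm:factor} with $b_0 = b$. The image $G$ of $\psi$ is a quotient of $\B$ by a coherent subsheaf. So Proposition \ref{prop:vanish}(ii) gives $H^1(G\tw{b}) = 0$. The torus has no proper subvarieties of positive dimension, and in particular no nonconstant meromorphic functions. By Lemma \ref{lem:jets}, the support of $E_m/G$ is a proper subvariety, so it is finite.

We next bound the length of $E_m/G$ from below. A germ of $E_m$ at $q(x_j)$ is a holomorphic germ $\sigma(z,w)$ at $(x_j,x_j)$, taken modulo the ideal $(w-z)^{m+1}$. Germs of $G$ have representatives with $\sigma(z,\cdot) \in \Ns$ for all $z$. Consider the functionals
\[ \sigma \mapsto \partial_z^\beta\, \ell_j(\sigma(z,\cdot)) \big|_{z = x_j}, \qquad |\beta| \leq m-n, \quad 1 \leq j \leq N. \]
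They have order at most $m$, so they vanish on that ideal. They also vanish on $G$. Those based at a common point are linearly independent, because the $\ell_j$ are. Distinct points of $\Omega$ have distinct images in $X$. So $E_m/G$ has length at least $N\nu_{m-n}$. By Lemma \ref{lem:cohom}(iv) and \eqref{eq:upper},
\[ N \nu_{m-n} \leq \nu_m b^d |\Lambda|. \]
Letting $m \to \infty$ and $b \to 1$ gives $N \leq |\Lambda|$.

(ii) For a Schwartz window, the lattices that give frames form an open set \cite{FK}. So the first paragraph of the proof also excludes frames with $|\Lambda| = 1$. By the duality principle \cite{GK}, $\G(p\varphi,\Lambda)$ is a Riesz sequence if and only if $\G(p\varphi,\Lambda^\circ)$ is a frame, where $\Lambda^\circ = \{\mu : \im(\lambda \cdot \overline{\mu}) \in \Z \text{ for all } \lambda \in \Lambda\}$. This lattice has covolume $1/|\Lambda|$. It defines the dual torus, so it is generic by Poincar\'e duality. \hfill\qed

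\medskip

The hypothesis on $\Lambda$ can be checked by a classical argument.

\begin{prop}\label{prop:periods}
Let $\Lambda = A_1\Z^d + A_2\Z^d$, where $A_1,A_2$ are complex $d\times d$ matrices and $A_1$ is invertible. If the entries of $\tau = A_1^{-1}A_2$ are algebraically independent over $\Q$, then $\Lambda$ is generic. In particular, almost every lattice is generic, and so is almost every separable lattice $A\Z^d \times B\Z^d \subseteq \R^{2d}$.
\end{prop}

\begin{proof}
We have $X \cong \R^{2d}/\Z^{2d}$ with complex coordinates $x + \tau y$. A rational alternating $2k$-form $\eta$ has type $(k,k)$ if and only if it vanishes whenever $k+1$ of its arguments lie in $\{(-\tau y,y) : y \in \C^d\}$. These are polynomial equations in $\tau$ with rational coefficients, so they hold for all $\tau$. By density, $\eta$ has type $(k,k)$ for every complex structure on $\R^{2d}$. Thus every complex structure, acting as a derivation, annihilates $\eta$. The complex structures span a nonzero ideal of $\mathfrak{sl}(2d,\R)$, hence all of it. So $\eta = 0$ if $0<k<d$. For a separable lattice, $\tau = -iA^{-1}B$.
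\end{proof}

We close the section with a consequence for sampling at the Nyquist density in a shift-invariant space.

\begin{cor}
Let $d \geq 2$, and let $A$ be a real $d \times d$ matrix with algebraically independent entries and $|\det A|<1$. There are constants $0<C_1\leq C_2$ such that every function $f = \sum_{m \in \Z^d} c_m \varphi(\cdot - m)$ with $c \in \ell^2(\Z^d)$ satisfies
\[ C_1 \Norm{c}^2 \leq \sum_{\kappa \in A\Z^d} |f(\kappa - x)|^2 \leq C_2 \Norm{c}^2 \qquad \text{for all } x \in \R^d. \]
\end{cor}

\begin{proof}
The lattice $A\Z^d \times \Z^d$ is generic, so it gives a Gaussian frame. Apply Parseval's identity to the modulations, which is fiberization over $\Z^d$. For $g \in L^2(\R^d)$, this gives
\[ \sum_{\kappa \in A\Z^d} \sum_{n \in \Z^d} |\langle g, \pi(\kappa,n)\varphi\rangle|^2 = \int_{[0,1)^d} \sum_{\kappa \in A\Z^d} \Bigl| \sum_{m \in \Z^d} g(y+m) \varphi(\kappa - y - m) \Bigr|^2 dy. \]
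For finitely supported $c$, take $g(y+m) = c_m \one_U(y)$, and let $U \subseteq [0,1)^d$ shrink to a point. The general case follows by density and by shifting $c$.
\end{proof}

%PLANE=================================================================
\section{Gaussian Gabor frames in $L^2(\R^2)$}\label{sec:plane}

From now on $d=2$, and $\Lambda$ is arbitrary. The intersection form on $H^{1,1}(X,\R)$ is given by $D^2 = 2|\Lambda| \det D$. It has signature $(1,3)$, it is even on $\NS(X)$, and $\omega^2 = 2|\Lambda|$.

\begin{theorem}\label{thm:plane}
For a lattice $\Lambda \subseteq \C^2$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\G(\varphi,\Lambda)$ is a frame for $L^2(\R^2)$.
\item $|\Lambda|<1$, and there is no integer $r \geq 1$ and nonzero $D \in \NS(X)$ with
\begin{equation}\label{eq:obstruction}
0 \leq D \leq r\omega \qquad \text{and} \qquad D^2 = 2r(r-1).
\end{equation}
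\end{enumerate}
\end{theorem}

Condition \eqref{eq:obstruction} forces $1 - 1/r \leq |\Lambda|$. So when $|\Lambda|<1$, only finitely many $r$, and finitely many lattice points $D$, need to be tested. A torus without curves has no nonzero semipositive integral class, so for such a torus (ii) says only that $|\Lambda|<1$.

The equation in \eqref{eq:obstruction} is known in algebraic geometry. It governs the semihomogeneous presentations of Yanagida and Yoshioka \cite{YY}. It also appears, as a Pell equation, in Rojas's computation \cite{R} of the cohomological rank functions of Jiang and Pareschi \cite{JP} for the ideal of a point. The numerical analysis in Step 3 below is of the same kind. Those works concern algebraic classes on abelian surfaces. Theorem \ref{thm:factor} is what connects them with frames over an arbitrary lattice.

\begin{example}
If $\Lambda = \Lambda_1 \times \Lambda_2 \subseteq \C \times \C$ with $|\Lambda_1| \geq 1$, then $D = \operatorname{diag}(1/|\Lambda_1|,0)$ satisfies \eqref{eq:obstruction} with $r=1$. Next let
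\[ \Lambda = \Z^2 \times \begin{pmatrix} a & a \\ -b & b \end{pmatrix} \Z^2, \qquad a,b>0, \]
a lattice of the kind studied in \cite{PR}. Then $|\Lambda| = 2ab$. When $a,b \geq 1/2$, the form $D = \operatorname{diag}(1/a,1/b)$ satisfies \eqref{eq:obstruction} with $r=2$.
\end{example}

We will use two further sets of published results. The first is Atiyah's $L^2$ index theorem \cite{A}, in Gromov's twisted form \cite[\S 2.3]{Gro}. For a coherent sheaf $G$ on $X$, write
\[ \chi_t(G) = \ch_2(G) + t\, \omega \cdot c_1(G) + t^2 |\Lambda| \rk G. \]
For a Hermitian bundle $E$, consider the $L^2$ harmonic $(0,i)$-forms on $\C^2$ with values in $q^*E$ and weight $e^{-\pi t|z|^2}$. The theorem says that the alternating sum of the von Neumann dimensions of these spaces is $\chi_t(E)$.

The second concerns Bridgeland stability. Suppose that $X$ is projective, and fix an ample class $h \in \NS(X)$. For $t \in \R$, put $\deg_t G = (c_1(G) + t \rk(G)\,\omega)\cdot h$. Let $\mathscr{T}_t$ consist of the sheaves whose nonzero torsion-free quotients all have $\deg_t>0$. Let $\mathscr{F}_t$ consist of the torsion-free sheaves whose subsheaves all have $\deg_t \leq 0$. Let $\mathscr{C}_t$ be the category of complexes whose cohomology sheaves lie in $\mathscr{F}_t$ in degree $-1$, lie in $\mathscr{T}_t$ in degree $0$, and vanish otherwise. Given a rational $\alpha>0$ and $\beta \in \NS(X)_\Q$ with $\beta \cdot h = t\, \omega \cdot h$, set
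\[ Z = -\bigl( \ch_2 + \beta \cdot c_1 + \tfrac12(\beta^2 - \alpha^2h^2) \rk \bigr) + i\alpha\, (c_1 + \beta \rk)\cdot h. \]
Finally, put $\Delta = c_1^2 - 2 \rk \ch_2$. Then the following hold.
\begin{enumerate}[(S1)]
\item $\mathscr{C}_t$ is abelian, being the heart of a bounded t-structure. On nonzero objects, $Z \neq 0$ and $\arg Z \in (0,\pi]$. Every object has a Harder--Narasimhan filtration with respect to $\arg Z$. See \cite[\S\S 6, 7, 15]{Br} and \cite[\S 6]{MS}.
\item Semistable objects satisfy $\Delta \geq 0$. This is \cite[Theorem 6.13]{MS}, where the auxiliary constant may be taken to be $0$ because $X$ has no curves of negative square.
\item Every nonzero object $G$ has $\Ext^1(G,G) \neq 0$ \cite[\S 15]{Br}.
\item If $0 \to G' \to G \to G'' \to 0$ is exact in $\mathscr{C}_t$ and $\Hom(G',G'') = 0$, then
\[ \dim \Ext^1(G',G') + \dim \Ext^1(G'',G'') \leq \dim \Ext^1(G,G). \]
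This is Mukai's lemma; see \cite[Lemma 2.7]{HMS}.
\end{enumerate}
By Riemann--Roch and Serre duality, objects of $\mathscr{C}_t$ also satisfy
\begin{equation}\label{eq:RR}
\dim \Ext^1(G,G) = 2 \dim \Hom(G,G) + \Delta(G),
\end{equation}
and this number is even.

\medskip

\noindent\emph{Proof of Theorem \ref{thm:plane}.}
(i) $\implies$ (ii). We saw in the proof of Theorem \ref{thm:generic} that a frame has $|\Lambda|<1$. Suppose that $(r,D)$ satisfies \eqref{eq:obstruction}. We first find an entire function $\vartheta \neq 0$ that vanishes on a coset $x+\Lambda$ and satisfies
\[ |\vartheta(z)| \leq C e^{\pi D(z,z)/(2r)}. \]
If $r=1$, then $D$ has rank one and descends to a polarization on an elliptic quotient of $X$. A theta function on that quotient will do.

If $r \geq 2$, then $D$ is a polarization of some type $(d_1,d_2)$ with $d_1d_2 = r(r-1)$. Since $r$ and $r-1$ are coprime, $\gcd(r,d_1)\gcd(r,d_2) = r$. Take the tensor product of two clock-and-shift representations, of sizes $r/\gcd(r,d_i)$. This makes $\C^r$ a unitary projective representation of $\Lambda$ with the cocycle of $-D/r$. It defines a projectively flat bundle $E$ with $\ch E = re^{D/r}$. The sections of $E$ are entire $\C^r$-valued functions $s$ for which $\Norm{s(z)} e^{-\pi D(z,z)/(2r)}$ is periodic. As $E$ is positive, Riemann--Roch gives $\dim H^0(X,E) = \ch_2 E = r-1$. If no nonzero section had a zero, then $\Os_X^{r-1}$ would be a subbundle, and $c_2(E)$ would vanish. But $c_2(E) = D^2/2 - \ch_2 E = (r-1)^2$. So some nonzero section has a zero, and we take $\vartheta$ to be one of its nonzero components.

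In both cases, $F(z) = e^{-\pi D(z,x)/r}\vartheta(z+x)$ vanishes on $\Lambda$, and $|F(z)| \leq C' e^{\pi|z|^2/2}$ because $D \leq r\omega$. For every $t>1$, the function $F(\cdot/t)$ lies in $\F_1$ and vanishes on $t\Lambda$. So $\G(\varphi,t\Lambda)$ is incomplete for all $t>1$. By openness \cite{FK}, $\G(\varphi,\Lambda)$ is not a frame.

\smallskip

(ii) $\implies$ (i). Suppose that $|\Lambda|<1$ and that $\G(\varphi,\Lambda)$ is not a frame. We will solve \eqref{eq:obstruction}. Fix $b_1>b_0>1$ with $b_1^2|\Lambda|<1$. Let $\I_0$ be the ideal sheaf of $0 \in X$. Lemma \ref{lem:limit} gives a module $\Ns$ of functions that vanish on $\Lambda$. Theorem \ref{thm:factor}, applied to evaluation, gives a coherent sheaf $\B$ and a nonzero map $\B \to \I_0$. Let $\A$ be the kernel of this map, and let $\I$ be its image.

\smallskip
\noindent\emph{Step 1: $X$ is not projective.}
In this case the intersection form is negative semidefinite on $\NS(X)_\R$. Hence there is a nonzero class $h_\infty \geq 0$ orthogonal to $\NS(X)$. For $h = \omega + s h_\infty$, the slopes $c_1(G)\cdot h/\rk G$ of the torsion-free quotients of $\A$ do not depend on $s$, and they are bounded below. Meanwhile $\omega \cdot h \to \infty$ as $s \to \infty$. So Proposition \ref{prop:vanish}(i) gives $H^2(\A\tw{b_0}) = 0$, and therefore $H^1(\I\tw{b_0}) = 0$.

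If $\Os_X/\I$ had finite length, Lemma \ref{lem:cohom}(iv) would give $1 \leq b_0^2|\Lambda|$, which is false. So $c_1(\I) = -D$, where $D$ is the class of a nonzero effective divisor. Then $D \geq 0$, and $D \leq \omega$ by Theorem \ref{thm:factor}(ii). Since $D^2$ is even and $0 \leq D^2 \leq \omega^2 < 2$, we have $D^2 = 0$. This solves \eqref{eq:obstruction} with $r=1$.

\smallskip
\noindent\emph{Step 2: if $X$ is projective, then $\I_0$ has a subobject with $\chi_t>0$.}
Fix an ample class $h$. For each $t$, there is a unique subsheaf $\A_t \subseteq \A$ with $\A_t \in \mathscr{T}_t$ and $\A/\A_t \in \mathscr{F}_t$. It is a term of the Harder--Narasimhan filtration of $\A$. So it equals a fixed sheaf $\A'$ for all $t$ in some open interval $U \subseteq (b_0,b_1)$.

Put $G = \B/\A'$, and let $t \in U$. The sheaf $G$ is an extension of $\I$ by $\A/\A'$, so it is nonzero and torsion-free. It lies in $\mathscr{T}_t$ by Theorem \ref{thm:factor}(ii), and clearly $\I_0 \in \mathscr{T}_t$. The map $G \to \I_0$ has kernel in $\mathscr{F}_t$ and torsion cokernel. It is therefore a monomorphism in $\mathscr{C}_t$.

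Proposition \ref{prop:vanish}(i) gives $H^2(\A'\tw{t}) = 0$, so $H^1(G\tw{t}) = 0$. Let $E = G^{\vee\vee}$, and let $m$ be the length of $E/G$. By Lemma \ref{lem:cohom}(iv), $H^1(E\tw{t}) = 0$ and $\dim_\Lambda H^0(E\tw{t}) \geq m$. In particular, there are no $L^2$ harmonic $(0,1)$-forms. The index theorem now gives
\[ \chi_t(G) = \chi_t(E) - m \geq 0 \qquad \text{for all } t \in U. \]
As $\chi_t(G)$ is a nonconstant polynomial in $t$, we may fix $t \in U$ with $\chi_t(G)>0$. On the other hand, $\chi_t(\I_0) = t^2|\Lambda| - 1 < 0$.

\smallskip
\noindent\emph{Step 3: the class $D$.}
By the Hodge index theorem, $\omega = \omega_N + \omega_T$, where $\omega_N \in \NS(X)_\R$, the class $\omega_T$ is orthogonal to $\NS(X)$, and $\omega_T^2<0$ unless $\omega_T = 0$. Choose a rational class $\beta$ close to $t\omega_N$, and a rational $\alpha>0$ with $\alpha^2h^2$ close to $-t^2\omega_T^2$. If $\omega_T = 0$, put $\omega' = \beta$. Otherwise put $\omega' = \beta + s\omega_T$, where $s>0$ is determined by $s^2\omega_T^2 = -\alpha^2h^2$. For sufficiently close approximations, we have $\beta \cdot h = t'\omega \cdot h$ with $t' \in U$, and
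\[ \omega' \leq b_1\omega, \qquad \re Z(G) < 0 < \re Z(\I_0). \]

So $\I_0$ is unstable in $\mathscr{C}_{t'}$, and its first Harder--Narasimhan factor $G_1$ has $\re Z(G_1)<0$. By \eqref{eq:RR}, $\dim \Ext^1(\I_0,\I_0) = 4$. By (S3) and parity, each factor has $\dim \Ext^1 \geq 2$. Repeated use of (S4) shows that there are exactly two factors $G_1$ and $G_2$, each with $\dim \Ext^1 = 2$. Then \eqref{eq:RR} gives $\Delta(G_i) \leq 0$, and (S2) gives $\Delta(G_i) = 0$.

The long exact sequence of cohomology sheaves shows that $G_1$ is a torsion-free sheaf. Write $\ch G_1 = (r,-D,k)$ with $r \geq 1$, so that $\ch G_2 = (1-r,D,-1-k)$. The equations $\Delta(G_i) = 0$ read
\[ D^2 = 2rk = 2(r-1)(k+1). \]
Hence $k = r-1$ and $D^2 = 2r(r-1)$. If $D=0$, then $r=1$ and $Z(G_2) = 1$, contrary to (S1). From $\im Z(G_2) \geq 0$ we get $D \cdot h \geq (r-1)\beta \cdot h \geq 0$. Together with $D^2 \geq 0$, this shows that $D \geq 0$.

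Finally, the inequalities $\re Z(G_1)<0$ and $\im Z(G_1) \geq 0$ say that
\[ (\beta - D/r)^2 > \alpha^2h^2 \qquad \text{and} \qquad (\beta - D/r)\cdot h \geq 0. \]
So $\omega' - D/r$ has positive square and nonnegative product with $h$. It is therefore positive definite, and we conclude that $D \leq rb_1\omega$.

This last inequality gives $1 - 1/r \leq b_1^2|\Lambda|$. Thus only finitely many pairs $(r,D)$ can arise as $b_1$ decreases to $1$. One of them occurs along a sequence $b_1 \to 1$, and that pair satisfies \eqref{eq:obstruction}. \hfill\qed

%BIBLIOGRAPHY==========================================================
\end{document}
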